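\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist{nosep}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mdp}{\textsc{Max Disjoint Paths}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Le}{\mathsf{L}}
\newcommand{\Ri}{\mathsf{R}}
\newcommand{\Hub}{\mathrm{Hub}}

\title{A Polylogarithmic Approximation for Disjoint Paths with\\ Constant Congestion on Planar and Minor-Free Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

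\begin{abstract}
The \mdp{} problem asks to connect as many of $k$ given terminal pairs as possible by edge-disjoint or vertex-disjoint paths. On undirected graphs it has a polylogarithmic approximation once every edge or vertex may be used a constant number of times. On digraphs, Chuzhoy et al.\ (STOC '07) showed that it stays polynomially hard to approximate under any constant congestion. For planar digraphs, Chekuri et al.\ (ICALP '16) obtained a polylogarithmic approximation with constant congestion when the demands are \emph{symmetric}. As far as we know, no such result was available for arbitrary demands, even on planar directed acyclic graphs (DAGs).

We give a randomized $(h\log n)^{O(1)}$-approximation with congestion $3$ for arbitrary demands on every digraph whose underlying graph has no $K_h$ minor. If the digraph is acyclic, then the congestion is $2$. Both vertices and edges may have capacities. The algorithm certifies its solution by a cut, so the result is also an approximate min-max theorem. Two consequences are the following.
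\begin{itemize}
\item \textbf{Implications for routing on planar DAGs}: The half-integral version of \mdp{} has a polylogarithmic approximation and a polylogarithmic integrality gap. With congestion $1$ the gap is $\Omega(k)$.
\item \textbf{Implications for cuts in minor-free digraphs}: The flow-cut gap of directed multicut is $(h\log n)^{O(1)}$. Kawarabayashi and Sidiropoulos (FOCS '21) proved a polylogarithmic bound for planar digraphs and left the minor-free case open.
\end{itemize}
\end{abstract}

\section{Introduction}

Deciding whether $k$ terminal pairs of a digraph can be connected by disjoint paths is NP-hard already for $k=2$~\cite{FHW}. Strong restrictions on the graph do not remove the difficulty: Chitnis~\cite{Chitnis} showed that the edge-disjoint version is W[1]-hard on planar DAGs, and asked what can be achieved there by approximation, or by allowing each edge to be used twice. We study these two relaxations together. We route as many pairs as we can, and allow each edge or vertex to be used a constant number of times. This number is called the \emph{congestion}.

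\paragraph{Prior work on routing with congestion in undirected graphs:}
Without congestion, the multicommodity flow relaxation has integrality gap $\Omega(k)$ even on planar graphs~\cite{GVY}. Moreover, the planar problem has no polylogarithmic approximation unless NP has quasi-polynomial time algorithms~\cite{CKN}. Constant congestion removes both obstacles. For edge-disjoint paths in planar graphs with congestion $2$, Chekuri et al.~\cite{CKS} gave a logarithmic approximation, and S\'eguin-Charbonneau and Shepherd~\cite{SS} a constant one. For general graphs, Chuzhoy~\cite{Chuzhoy} gave a polylogarithmic approximation with constant congestion. Chuzhoy and Li~\cite{CL} lowered the congestion to $2$, and Chekuri and Ene~\cite{CE13} treated vertex capacities.

\paragraph{Prior work on routing with congestion in directed graphs:}
Randomized rounding gives a constant approximation with congestion $O(\log n/\log\log n)$~\cite{RT}, and an $n^{O(1/\kappa)}$-approximation with constant congestion $\kappa$ (see~\cite{KSt}). Chuzhoy et al.~\cite{CGKT} proved a matching hardness of $n^{\Omega(1/\kappa)}$, unless NP has randomized quasi-polynomial time algorithms. Polylogarithmic guarantees therefore need a restricted input. The two closest lines of work are the following.
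\begin{itemize}
\item \textbf{Symmetric demands}: Here a pair counts as routed only if it is connected in both directions. Chekuri and Ene~\cite{CE15} extended the well-linked decomposition of~\cite{CKS} to this setting. Chekuri, Ene and Pilipczuk~\cite{CEP} then obtained a polylogarithmic approximation with constant congestion on planar digraphs. This approach rests on strong connectivity, so it does not apply to DAGs.
\item \textbf{Fractional routing}: Kawarabayashi and Sidiropoulos~\cite{KS} showed that on planar digraphs the minimum multicut is at most $O(\log^2 n)$ times the maximum \emph{fractional} multiflow. Chekuri and Jain~\cite{CJ} extended this to vertex capacities. On general digraphs the gap can be $\widetilde\Omega(n^{1/7})$~\cite{CK}. The planar results round the cut relaxation and do not produce integral paths.
\end{itemize}

\begin{table}[h]
\centering
\small
\begin{tabular}{|l|l|c|l|}
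\hline
\textbf{Graph class} & \textbf{Demands} & \textbf{Congestion} & \textbf{Approximation ratio}\\ \hline\hline
Planar undirected & arbitrary & $2$ & $O(1)$~\cite{SS}\\ \hline
General undirected & arbitrary & $2$ & $\log^{O(1)}k$~\cite{CL}\\ \hline
General digraphs & arbitrary & constant $\kappa$ & $n^{\Theta(1/\kappa)}$~\cite{KSt,CGKT}\\ \hline
Planar digraphs & symmetric & $O(1)$ & polylogarithmic~\cite{CEP}\\ \hline
$K_h$-minor-free digraphs & arbitrary & $3$ & $(h\log n)^{O(1)}$ \textbf{[this paper]}\\ \hline
$K_h$-minor-free DAGs & arbitrary & $2$ & $(h\log n)^{O(1)}$ \textbf{[this paper]}\\ \hline
\end{tabular}
\caption{Routing with constant congestion. The first two rows concern edge capacities.}
\label{table}
\end{table}

\paragraph{Our result:}
We work with the following capacitated problem.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\mdp\\
\emph{\underline{Input}}: A digraph $G=(V,E)$, capacities $c:V\cup E\to\{1,2,\ldots\}\cup\{\infty\}$, and terminal pairs $(s_i,t_i)$ for $i\in[k]$, not necessarily distinct.\\
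\emph{\underline{Solution}}: A \emph{routing} of a set $I\subseteq[k]$, i.e., one $s_i\leadsto t_i$ path for each $i\in I$. It has \emph{congestion $\kappa$} if every $x\in V\cup E$ lies on at most $\kappa\cdot c(x)$ of the paths.\\
\emph{\underline{Goal}}: Maximize $|I|$ subject to a given congestion.
\end{minipage}}
\end{center}

Unit capacities on the edges only give the edge-disjoint version, and unit capacities on the vertices give the vertex-disjoint version. We write $n=|V|+|E|+k$. A \emph{cover} consists of sets $X\subseteq V\cup E$ and $D\subseteq[k]$ such that $X$ meets every $s_i\leadsto t_i$ path with $i\notin D$. Its \emph{cost} is $c(X)+|D|$. A routing with congestion $\kappa$, even a fractional one, has value at most $\kappa\cdot c(X)+|D|$.

\begin{theorem}\label{thm:main}
There is a randomized algorithm with expected polynomial running time that, given $h$ and an instance of \mdp{} whose underlying undirected graph has no $K_h$ minor, returns a routing of a set $I$ with congestion $3$ and a cover of cost at most $(h\log n)^{O(1)}\cdot|I|$. If $G$ is a DAG, then the routing has congestion $2$.
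\end{theorem}

Thus $|I|$ is within a factor $(h\log n)^{O(1)}$ of the value of the flow relaxation. The same holds in comparison with the best routing of congestion $1$, $2$ or $3$. Planar digraphs are covered by $h=5$.

The proof borrows several ideas. We use a separator theorem for intersection graphs, due to Lee~\cite{Lee}, in the algorithmic form of Korhonen and Lokshtanov~\cite{KL}. Passing to a neighbourhood when there is no small separator follows Fox and Pach~\cite{FP}. Recording reachability along a directed path follows Thorup~\cite{Thorup}, and our labels are 2-hop labels in the sense of Cohen et al.~\cite{CHKZ}. We also use the cut-matching game~\cite{KRV} with the entropy potential of~\cite{KKOV}, and dependent random choice~\cite{FS}. Densely intersecting linkages were used to obtain small congestion in digraphs by Masa\v{r}\'ik et al.~\cite{MMPRS}. The main new ingredient is a replacement for the well-linked decomposition. It is driven by the number of pairs $i$ with $s_i\leadsto v\leadsto t_i$ for a vertex $v$, a quantity that does not change when paths are rerouted.

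\paragraph{Placing Theorem~\ref{thm:main} in the context of prior work:}
To our knowledge, Theorem~\ref{thm:main} is the first subpolynomial approximation with constant congestion for arbitrary demands on planar digraphs, or even on planar DAGs (see Table~\ref{table}). For the class considered in~\cite{Chitnis}, it shows that the half-integral problem has a polylogarithmic approximation.

The theorem is tight in two respects. First, it fails with congestion $1$ on planar DAGs, by the example of~\cite{GVY}. Draw $k$ left-to-right paths of unit capacity so that every two cross once, and replace each crossing by a shared edge. No two pairs can be routed disjointly, but every cover costs at least $k/2$. Second, the dependence on $h$ must be polynomial, by~\cite{CGKT,CK}, because every instance excludes $K_{n+1}$.

Finally, the cover yields a flow-cut theorem. Extending their planar result to minor-free digraphs was left open by Kawarabayashi and Sidiropoulos~\cite{KS}; see also~\cite{CJ}. On planar digraphs their bound is much better than ours.

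\begin{corollary}\label{cor:multicut}
In a $K_h$-minor-free digraph with nonnegative rational or infinite capacities on vertices and edges, one can find in expected polynomial time a multicut whose capacity is at most $(h\log n)^{O(1)}$ times the value of a maximum fractional multiflow.
\end{corollary}

\paragraph{Organization of the paper:}
Sections~\ref{sec:group} and~\ref{sec:block} develop two structural tools. Section~\ref{sec:relay} builds local routings, called relays, and Section~\ref{sec:combine} combines them. Theorem~\ref{thm:main} and Corollary~\ref{cor:multicut} are proved in Section~\ref{sec:proof}. Section~\ref{sec:open} lists open questions.

\paragraph{Notation:}
We write $[d]=\{1,\ldots,d\}$, and $\log$ has base $2$. Hidden constants are absolute. Paths and walks are directed and may consist of one vertex. We write $u\leadsto v$ if $v$ is reachable from $u$. A family of walks may have repeated members. Two walks \emph{meet} if they share a vertex. The \emph{intersection graph} of a family has the walks as vertices, and an edge between any two that meet. By the \emph{components} of a family we mean those of its intersection graph. Throughout, ``we can find'' means in expected polynomial time.

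\section{Routing with Constant Congestion on Minor-Free Digraphs}

We first normalize the instance. We may assume $n\ge4$ and $5\le h\le n+1$. Subdivide every edge and give its capacity to the new vertex. For each $i\in[k]$, add a new vertex of capacity $1$ with a single edge into $s_i$, and make it the source of pair $i$. These steps create no $K_h$ minor and preserve acyclicity. So from now on:
\begin{itemize}
\item $G$ has $n$ vertices, and only vertices have capacities;
\item the sources are distinct vertices of capacity $1$.
\end{itemize}
A vertex set \emph{separates} pair $i$ if it meets every $s_i\leadsto t_i$ path. A set $X$ that separates all pairs gives a cover of cost $c(X)$ in the original instance.

Let $\kappa=2$ if $G$ is a DAG, and $\kappa=3$ otherwise. A family of walks has congestion $\kappa$ if every vertex $v$ belongs to at most $\kappa\cdot c(v)$ of them. It suffices to route along walks, since walks can be shortened to paths. Put $\lambda=h\log n$. Below, $G'$ denotes an arbitrary subgraph of $G$, and $n$ and $\lambda$ keep their values.

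The algorithm gradually lowers the largest number of pairs $i$ with $s_i\leadsto v\leadsto t_i$ for a single vertex $v$. In each step it either deletes a cheap vertex set, or sets aside some pairs together with many alternative routings for them. The routings from different steps may overlap heavily. However, those found while this number is about $w$ can be thinned out to disjoint groups of about $w$ pairs each. We begin with this thinning step.

\subsection{Grouping walks of small ply}\label{sec:group}

Korhonen and Lokshtanov~\cite{KL} give a randomized polynomial-time algorithm that, for graphs $J$ and $K$, finds either an induced minor model of $K$ in $J$, or a set of
$O\big(|V(K)|^2\sqrt{|V(K)|+|E(K)|}\sqrt{|E(J)|}\big)$
vertices whose deletion leaves components with at most $\frac23|V(J)|$ vertices.

Let $J$ be the intersection graph of a family of walks in $G$, and let $K$ be $K_h$ with every edge subdivided once. As observed by Lee~\cite{Lee}, $K$ is not an induced minor of $J$. Indeed, the $h$ original vertices of $K$ would give $h$ disjoint connected subgraphs of the underlying graph of $G$. The subdivision vertices would give pairwise disjoint connected subgraphs, each meeting exactly its two of the former ones. Together these would contain a $K_h$ minor.

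Hence there is $\sigma=O(h^5)$, $\sigma\ge1$, with the following property. From a connected family of $N\ge2$ walks with $m$ meeting pairs, we can remove at most $\sigma\sqrt m$ walks so that every component has at most $2N/3$ members. We call this \emph{splitting} the family. The excluded minor is used in no other way.

\begin{lemma}\label{lem:frag}
Given $r\ge1$ and a family of $N$ walks with $m$ meeting pairs, we can find at most $6\sigma\sqrt{mN/r}$ walks whose removal leaves components with at most $r$ members.
\end{lemma}
\begin{proof}
Split components with more than $r$ members for as long as there are any. For $j\ge0$, consider the components that get split and have size in $\big((3/2)^jr,(3/2)^{j+1}r\big]$. They are pairwise disjoint, so there are at most $(2/3)^jN/r$ of them, and they contain at most $m$ meeting pairs in total. By Cauchy--Schwarz, splitting them removes at most $\sigma\sqrt{(2/3)^jmN/r}$ walks. Finally, $\sum_{j\ge0}(2/3)^{j/2}<6$.
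\end{proof}

\begin{definition}[\textbf{ply}]
A vertex $v$ \emph{lies between} $s$ and $t$ in $G'$ if $s\leadsto v\leadsto t$ in $G'$. The \emph{ply} of a family of walks in $G'$ is the maximum, over all vertices $v$, of the number of walks such that $v$ lies between their first and last vertex.
\end{definition}

The vertex $v$ need not be on these walks. In particular, the ply depends only on their ends.

\begin{lemma}\label{lem:triangle}
If a family has ply at most $p$ and its intersection graph has $m$ edges, then this graph has at most $pm$ triangles.
\end{lemma}
\begin{proof}
For every two meeting walks $P,Q$ fix a common vertex $x_{PQ}$. Consider a triangle. Any two of its three fixed vertices lie on a common walk, so one of them reaches the other. Every tournament on three elements has a Hamiltonian path. Hence we can name the walks $P,Q,R$ so that $x_{PQ}\leadsto x_{QR}\leadsto x_{PR}$. Then $x_{QR}$ lies between the first and last vertex of $P$. Charge the triangle to the edge $QR$. Each edge is charged at most $p$ times.
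\end{proof}

\begin{lemma}\label{lem:group}
Let $\Lambda=256\sigma^2\log^2n$. Given a family $\F$ of $N\le n^2$ walks of ply at most $p$ in $G'$, where $p\ge 1$, we can find disjoint subfamilies of $\F$, called \emph{groups}, such that
\begin{enumerate}[(i)]
\item the groups contain at least $N/\Lambda$ walks in total;
\item walks in different groups do not meet;
\item each group has at most $\Lambda p$ members;
\item for each group, some walk of $\F$ meets all of its members.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L=8\log n$, so that $\Lambda=4(\sigma L)^2$. While some component has $N'\ge2$ members and $m'\le N'^2/(\sigma L)^2$ meeting pairs, split it. This removes at most $N'/L$ walks. A walk belongs to at most $\log_{3/2}n^2\le L/2$ components that get split, so at least $N/2$ walks remain. Every remaining component with one member becomes a group.

Consider any other remaining component. It has $N'$ members and $m'>N'^2/(\sigma L)^2$ edges. Its members of degree at least $N'/(\sigma L)^2$ have total degree at least $m'$. By Lemma~\ref{lem:triangle}, the numbers of edges inside the neighbourhoods of all members sum to at most $3pm'$. So some member $Q$ has degree $\Delta\ge N'/(\sigma L)^2$ and at most $3p\Delta$ edges inside its neighbourhood.

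Keep only the $\Delta$ neighbours of $Q$, and apply Lemma~\ref{lem:frag} to them with $r=432\sigma^2p\le\Lambda p$. This removes at most $\Delta/2$ of them. The resulting components become groups. They satisfy (ii)--(iv) and contain at least $2N'/\Lambda$ walks. Summing over all components gives (i).
\end{proof}

\subsection{Finding a large block}\label{sec:block}

\begin{lemma}\label{lem:hub}
Let $\Gamma=6\Lambda\log^2n$. We can find for each vertex $u$ of $G'$ a set $\Hub(u)$ of at most $\Gamma$ vertices such that, whenever $u\leadsto v$ in $G'$, some vertex of $\Hub(u)\cap\Hub(v)$ lies between $u$ and $v$.
\end{lemma}
\begin{proof}
Start with empty sets. Call $(u,v)$ \emph{open} if $u\leadsto v$ and the conclusion does not yet hold for it; we allow $u=v$. In one round, take a path for each open pair and apply Lemma~\ref{lem:group} with $p=n^2$.

For each group, let $Q$ be a path that meets all of its members. Arrange the vertices of $Q$, in their order, in a balanced binary search tree. For each end $u$ of a member of the group, consider the first vertex of $Q$ reachable from $u$, and the last vertex of $Q$ that reaches $u$. Add each of these that exists to $\Hub(u)$, together with its ancestors in the tree. By (ii), a vertex is an end in at most one group, so its set grows by at most $2(\log n+1)\le3\log n$.

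Suppose that the path of $(u,v)$ is in the group. Since it meets $Q$, the first vertex $x$ of $Q$ reachable from $u$ is not later on $Q$ than the last vertex $y$ of $Q$ that reaches $v$. The lowest common ancestor of $x$ and $y$ is on the subpath of $Q$ from $x$ to $y$, and it belongs to $\Hub(u)\cap\Hub(v)$. So each round closes at least a $1/\Lambda$ fraction of the open pairs, and there are at most $2\Lambda\log n$ rounds.
\end{proof}

\begin{definition}[\textbf{incidences and blocks}]
An \emph{incidence} of $G'$ is a pair $(i,v)$ such that $v$ lies between $s_i$ and $t_i$ in $G'$. A \emph{block} is a nonempty product $Z\times H$ all of whose elements are incidences. A vertex set $X$ \emph{destroys} an incidence of $G'$ if it is not an incidence of $G'-X$.
\end{definition}

\begin{lemma}\label{lem:block}
Let $W\subseteq[k]$ and $w\ge1$. Call $v$ \emph{heavy} if $G'$ has at least $w$ incidences $(i,v)$ with $i\in W$. Let $\E$ be the set of incidences $(i,v)$ with $i\in W$ and $v$ heavy. If $\E\ne\emptyset$, then we can find a block $Z\times H\subseteq\E$ with
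\[
|Z|\,|H|\ \ge\ \frac{w}{4\Gamma^4k}\,|\E|.
\]
\end{lemma}
\begin{proof}
Using Lemma~\ref{lem:hub}, define for any two vertices $x,y$
\begin{align*}
Z_{xy}&=\{i\in W:\ s_i\leadsto x,\ y\leadsto t_i,\ x\in\Hub(s_i),\ y\in\Hub(t_i)\},\\
H_{xy}&=\{v\text{ heavy}:\ x\leadsto v\leadsto y,\ \ x,y\in\Hub(v)\}.
\end{align*}
The union of the products $Z_{xy}\times H_{xy}$ is $\E$. Each $i$ and each $v$ belongs to at most $\Gamma^2$ of these sets. The products with $|Z_{xy}|<w/(2\Gamma^2)$ therefore contain at most half of the incidences at each heavy vertex, and the other products contain at least $|\E|/2$ incidences. Since $\sum_{x,y}|Z_{xy}|\le\Gamma^2k$, one of the latter has $|H_{xy}|\ge|\E|/(2\Gamma^2k)$.
\end{proof}

\subsection{Block $\Rightarrow$ relay or efficient cut}\label{sec:relay}

\begin{definition}[\textbf{relay}]
Let $1\le g\le d$ be integers. A \emph{$(g,d)$-relay} on a set $Y$ of $g$ terminal pairs consists of an $s_i\leadsto t_i$ walk $R_{i,j}$ for each $i\in Y$ and $j\in[g]$, and a \emph{colour} from $[d]$ for each of these walks, such that
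\begin{enumerate}[(R1)]
\item for each $j$, the \emph{column} $\{R_{i,j}:i\in Y\}$ has congestion $\kappa$;
\item for each $i$, the walks of the \emph{row} $\{R_{i,j}:j\in[g]\}$ have distinct colours;
\item any two walks of the same colour meet.
\end{enumerate}
\end{definition}

Each column is a routing of $Y$. Conditions (R2) and (R3) will keep a large part of the relay inside one group when we apply Lemma~\ref{lem:group}.

\begin{lemma}\label{lem:relay}
There is $\gamma\in(0,1)$, depending only on $h$ and $n$, with $1/\gamma\le\lambda^{O(1)}$ and the following property. Given a block $Z\times H$ of $G'$ and $d\in[n]$, we can find either
\begin{enumerate}[(a)]
\item a $(\lceil\gamma d\rceil,d)$-relay in $G'$ on a subset of $Z$, or
\item a nonempty vertex set $X$ that destroys at least $\frac{c(X)}{d}|Z||H|$ incidences of the block.
\end{enumerate}
If $d=1$, then the outcome is (a).
\end{lemma}

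We call a set as in (b) \emph{efficient}. The rest of this section proves Lemma~\ref{lem:relay}. For $0<\varepsilon\le1$ let $\eta(\varepsilon)=\varepsilon^4/(128\log n)$. Define, in this order,
\begin{gather*}
\eta_0=\eta(1/4),\qquad \rho=\frac{24\log n}{\eta_0},\qquad \delta_0=\frac{\eta_0^2}{23040\,\sigma^2\rho^3},\qquad \delta=\frac{\delta_0^2}{32},\\
\zeta=\frac{\delta^2}{160},\qquad \mu=\frac{\delta\zeta^2}{8},\qquad \tau=\frac{\mu\zeta^2}{2},\qquad \gamma=\min\Big\{\eta(\zeta/3),\ \frac{\tau}{25}\Big\}.
\end{gather*}
If $\gamma d\le1$, then one path for one pair of $Z$ is the required relay. So assume $\gamma d>1$. This implies $d\ge10$, $\delta d\ge40$ and $\zeta d\ge6$.

\subsubsection{Sampling the block}

Take disjoint sets $\Le$ and $\Ri$ of $d$ \emph{slots} each. Independently and uniformly, choose $i_x\in Z$ for each $x\in\Le$, and $v_y\in H$ for each $y\in\Ri$.

Let $I\subseteq\Le$ and $J\subseteq\Ri$. A \emph{source linkage} on $(I,J)$ is a family of paths in $G'$ with congestion $1$, in which each path is assigned slots $x\in I$ and $y\in J$ and runs from $s_{i_x}$ to $v_y$, and no slot is used twice. A \emph{sink linkage} is defined in the same way, except that the path runs from $v_y$ to $t_{i_x}$. A largest linkage of either kind is found by one maximum flow computation, in which each slot has capacity $1$.

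\begin{claim}\label{cl:sample}
Fix $0<\varepsilon\le1$. With probability at least $3/4$, the following holds for both kinds of linkage and all $I,J$ with $|I|,|J|\ge\varepsilon d$. If the largest linkage on $(I,J)$ has fewer than $\eta(\varepsilon)d$ paths, then the vertices in a minimum cut form an efficient set.
\end{claim}
\begin{proof}
Write $\eta=\eta(\varepsilon)$. For a vertex set $X$, let $f(X)$ be the fraction of the block that it destroys. Let $\hat f(X)$ be the fraction of $(x,y)\in\Le\times\Ri$ for which it destroys $(i_x,v_y)$.

A cut of value less than $\eta d$ consists of fewer than $\eta d\le\varepsilon d/2$ slots and a vertex set $X$ with $c(X)<\eta d$. The set $X$ destroys $(i_x,v_y)$ for all other slots $x\in I$ and $y\in J$. So $\hat f(X)\ge\varepsilon^2/4$. In particular $X\ne\emptyset$, so such a cut exists only if $\eta d>1$. If $f(X)\ge\varepsilon^2/8$, then $f(X)\ge\eta>c(X)/d$ and $X$ is efficient.

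For a fixed $X$, the variable $\hat f(X)$ has mean $f(X)$. It is a function of $2d$ independent choices, each of which affects it by at most $1/d$. The bounded differences inequality~\cite{McD} gives
\[
\Pr\big[\hat f(X)\ge f(X)+\varepsilon^2/8\big]\ \le\ e^{-\varepsilon^4d/64}\ \le\ n^{-2\eta d}.
\]
There are at most $n^{\eta d}$ nonempty sets with $c(X)<\eta d$. The probability that this deviation occurs for one of them is at most $n^{-\eta d}\le1/4$.
\end{proof}

We will ask for linkages only with $\varepsilon=1/4$ and $\varepsilon=\zeta/3$. If a requested linkage does not exist, we test whether the minimum cut gives an efficient set. If it does, we return that set. Otherwise we restart with a fresh sample. By Claim~\ref{cl:sample}, an attempt ends in a restart with probability at most $1/2$. It remains to build a relay when all requested linkages exist.

\subsubsection{Two linkages that meet often}

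\begin{claim}\label{cl:dense}
We can find source linkages $\A$ and $\B$ such that at least $\delta_0d^2$ pairs in $\A\times\B$ meet.
\end{claim}
\begin{proof}
We collect source linkages in rounds. Let $\F$ be the family of all paths collected so far. We view each path as an edge between its two slots.

In a round, apply Lemma~\ref{lem:frag} to $\F$ with $r=d/10$, and let $\F_0$ be the set of removed paths. If $|\F_0|>\eta_0d/8$, then stop. Otherwise consider the multigraph on $\Le\cup\Ri$ with edge set $\F\setminus\F_0$. Paths with a common slot meet, so each of its components has at most $d/10$ edges, and hence at most $d/5$ slots. Let $S$ be a union of components that contains between $d/4$ and $d/2$ slots of $\Le$, and let $\bar S$ be its complement. One of these two sides contains a set $J$ of at least $d/2$ slots of $\Ri$. The other contains a set $I$ of at least $d/4$ slots of $\Le$. Add to $\F$ a source linkage on $(I,J)$ with at least $\eta_0d$ paths. The paths of $\F_0$ stay in $\F$.

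We show that at most $\rho$ linkages are added. Give each slot $u$ a probability distribution $\pi_u$ on $\Le\cup\Ri$, initially concentrated on $u$. When a path with slots $x,y$ is added, replace both $\pi_x$ and $\pi_y$ by their average. By concavity, the total entropy of the distributions never decreases. It starts at $0$ and is at most $2d\log(2d)\le4d\log n$.

Consider a round that adds a linkage, and its sides $S,\bar S$. Call the mass of $\pi_u$ on the side not containing $u$ \emph{misplaced}. Initially no mass was misplaced. Each earlier averaging within a side preserved the total misplaced mass, and each earlier averaging across the sides raised it by at most $1$. All earlier edges across the sides are in $\F_0$. So the total misplaced mass is at most $\eta_0d/8$, and at most $\eta_0d/2$ slots have misplaced mass above $1/4$. At least $\eta_0d/2$ of the new paths avoid these slots.

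Let $x,y$ be the slots of such a path. The entropy gained by averaging is twice the mutual information between a fair coin and a sample drawn from $\pi_x$ or $\pi_y$ according to the coin. The side of the sample predicts the coin with error at most $1/4$. By Fano's inequality the gain is at least $2(1-H_2(1/4))>1/3$, where $H_2$ is the binary entropy. So the round gains at least $\eta_0d/6$, and there are at most $\rho$ such rounds.

When we stop, let $m$ be the number of meeting pairs in $\F$. Since $|\F|\le\rho d$, Lemma~\ref{lem:frag} gives $\eta_0d/8<6\sigma\sqrt{10\rho m}$, that is, $m>\delta_0\rho^2d^2$. Some two of the linkages account for at least $m/\rho^2$ of these pairs. If the two coincide, we let $\A$ and $\B$ be separate copies of that linkage.
\end{proof}

The next claim is what saves one unit of congestion on DAGs. If $G$ is a DAG, fix a topological order.

\begin{claim}\label{cl:dag}
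We can find source linkages $\A$ and $\B$ such that at least $\delta d^2$ pairs in $\A\times\B$ meet and, if $G$ is a DAG, no path of $\A$ ends later than any path of $\B$.
\end{claim}
\begin{proof}
Start from Claim~\ref{cl:dense}. If $G$ is not a DAG, we are done. Otherwise list the at most $2d$ paths of $\A$ and $\B$ in the order of their last vertices. At most $\delta_0d^2/2$ pairs are at distance at most $\delta_0d/4$ in the list. So at least $\delta_0d^2/2$ meeting pairs of $\A\times\B$ each span more than $\delta_0d/4$ of the fewer than $2d$ gaps of the list. Some gap is then spanned by at least $\delta_0^2d^2/16$ of them. After exchanging the names $\A$ and $\B$ if necessary, at least half of these have their path from $\A$ before the gap. Keep the paths of $\A$ before the gap and the paths of $\B$ after it.
\end{proof}

\subsubsection{Connecting every entry to every exit}

Fix $\A$ and $\B$ as in Claim~\ref{cl:dag}. Each has at most $d$ paths. A meeting pair $(A,B)\in\A\times\B$ is called a \emph{crossing}. We place it at one common vertex of $A$ and $B$. On every path, order its crossings by their position, breaking ties arbitrarily.

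Let $q=\lceil\delta d/8\rceil\le\delta d/4$. On each $A\in\A$ with more than $2q$ crossings, call the first $q$ crossings \emph{early}, the last $q$ \emph{late}, and the others \emph{middle}. There are at least $\delta d^2-2qd\ge\delta d^2/2$ middle crossings. Call $B\in\B$ \emph{rich} if it has at least $\delta d/4$ middle crossings. The other paths of $\B$ have at most $\delta d^2/4$ middle crossings in total, so at least $\delta d/4$ paths are rich.

For a rich $B$, divide its middle crossings, in their order on $B$, into a first and a second half of nearly equal size. Let $U_B,U'_B\subseteq\A$ be the paths that take part in the first and in the second half. Both sets have at least $\delta d/10$ members. Let $z_B$ be the vertex of the last crossing of the first half.

\begin{definition}[\textbf{connector}]
A \emph{connector} from $P\in\B$ to $P'\in\B$ is a triple $(A,B,A')$ such that $B$ is rich, $(A,A')\in U_B\times U'_B$, the pair $(A,P)$ is an early crossing, and $(A',P')$ is a late crossing.
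\end{definition}

A connector gives a walk from the first vertex of $P$ to the last vertex of $P'$. The walk follows $P,A,B,A',P'$ in turn and switches at the crossings. It moves forward on each path: on $A$ from an early to a middle crossing, on $B$ from the first half to the second, and on $A'$ from a middle to a late crossing. It contains $z_B$.

\begin{claim}\label{cl:connect}
We can find two disjoint sets of at least $\zeta d/3$ paths of $\B$ each, called \emph{entries} and \emph{exits}, such that there are at least $\tau d^3$ connectors from every entry to every exit.
\end{claim}
\begin{proof}
Call $(A,A')\in\A\times\A$ \emph{poor} if it belongs to $U_B\times U'_B$ for fewer than $\mu d$ rich paths $B$. Summed over all rich $B$, the sets $U_B\times U'_B$ contain at most $\mu d^3$ poor pairs. So for some rich $B^*$, the set $U_{B^*}\times U'_{B^*}$ contains at most $4\mu d^2/\delta=\zeta^2d^2/2$ poor pairs.

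The paths of $U_{B^*}$ have at least $q\cdot\delta d/10\ge2\zeta d^2$ early crossings in total. Hence at least $\zeta d$ paths $P\in\B$ take part in at least $\zeta d$ of these crossings each. In the same way, at least $\zeta d$ paths $P'\in\B$ take part in at least $\zeta d$ late crossings with paths of $U'_{B^*}$.

For any such $P$ and $P'$, there are at least $\zeta^2d^2$ pairs $(A,A')\in U_{B^*}\times U'_{B^*}$ with $(A,P)$ early and $(A',P')$ late. At least $\zeta^2d^2/2$ of them are not poor, and each of those extends to at least $\mu d$ connectors. This gives $\tau d^3$ connectors. Finally, choose $\lfloor\zeta d/2\rfloor\ge\zeta d/3$ of the paths $P$ as entries, and equally many of the paths $P'$, other than the entries, as exits.
\end{proof}

\subsubsection{Assembling the relay}

Let $I\subseteq\Le$ be the left slots of the entries, and let $J\subseteq\Ri$ be the right slots of the exits. Ask for a sink linkage on $(I,J)$ with at least $\eta(\zeta/3)d$ paths. Keep a set $\CC$ of exactly $g=\lceil\gamma d\rceil\le2\gamma d$ of them.

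Each path of $\CC$ starts at the last vertex of an exit, and ends at the sink of the pair at whose source an entry starts. Different paths of $\CC$ give different entries and different exits. The entries belong to one linkage and sources have capacity $1$, so these $g$ terminal pairs are distinct. Let $Y\subseteq Z$ be the set of these pairs. For $i\in Y$, let $P_i$, $P'_i$ and $C_i$ be its entry, its exit and its path in $\CC$.

Go through all $(i,j)\in Y\times[g]$ in any order. For each, choose a connector $(A,B,A')$ from $P_i$ to $P'_i$ that contains
\begin{itemize}
\item none of the $2g$ paths $P_{i'},P'_{i'}$ with $i'\in Y$;
\item no path of a connector chosen earlier in column $j$;
\item no path that is the middle member of a connector chosen earlier in row $i$.
\end{itemize}
At most $6g$ paths are forbidden, and each belongs to at most $2d^2$ triples. Since $12gd^2\le24\gamma d^3<\tau d^3$, Claim~\ref{cl:connect} guarantees a choice. Let $R_{i,j}$ be the walk of the connector followed by $C_i$. This is an $s_i\leadsto t_i$ walk. Its colour is $B$, where we number the paths of $\B$ by elements of $[d]$.

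Condition (R2) holds by the third rule. Condition (R3) holds because all walks of colour $B$ contain $z_B$. For (R1), fix a column. By the first two rules, each path of $\A$, $\B$ and $\CC$ is used by at most one walk of the column. Each of the three linkages has congestion $1$, so the column has congestion $3$.

Now let $G$ be a DAG, and let $v$ be a vertex. If $v$ is on no path of $\A$, then only $\B$ and $\CC$ contribute at $v$. If $v$ is on a path of $\A$, then by Claim~\ref{cl:dag} it is not later than the last vertex of any $P'_i$, which is the first vertex of $C_i$. So $v\in C_i$ implies $v\in P'_i$. Hence every walk of the column that contains $v$ uses a path of $\A$ or $\B$ that contains $v$. In both cases at most $2c(v)$ walks of the column contain $v$. This completes the proof of Lemma~\ref{lem:relay}.\qed

\subsection{Many relays $\Rightarrow$ a large routing}\label{sec:combine}

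\begin{lemma}\label{lem:combine}
Suppose that we are given $M\ge 1$ $(g,d)$-relays in $G'$ on disjoint sets of terminal pairs, and that no vertex lies between the terminals of more than $2w$ of these $Mg$ pairs. Then we can find a routing with congestion $\kappa$ of at least
\[
\frac{Mg}{64\Lambda^4}\cdot\frac{g^3}{wd^2}
\]
pairs.
\end{lemma}
\begin{proof}
The relays have $Mg^2\le n^2$ walks, with $g$ walks for each pair. So the ply of these walks is at most $2wg$. Lemma~\ref{lem:group} gives groups with at most $2\Lambda wg$ walks each and at least $Mg^2/\Lambda$ walks in total.

Form a bipartite graph. One side consists of the $Mg$ terminal pairs. The other consists of the $Md$ combinations of a relay and a colour. Each walk in a group gives an edge from its pair to its relay and colour. By (R2) there are no parallel edges. Let $a=g^2/(4\Lambda d)$, and repeatedly delete vertices of degree less than $a$. There are at most $2Md$ vertices, so at least $Mg^2/(2\Lambda)$ edges remain. Every remaining component is a simple bipartite graph of minimum degree at least $a$, and so has at least $a^2$ edges.

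Walks that give adjacent edges belong to the same relay. They also meet, either in their source or by (R3). So the walks of a remaining component lie in one relay and in one group. By the bound on the size of a group, the number of groups that contain a remaining component is at least
\[
\frac{Mg^2/(2\Lambda)}{2\Lambda wg}=\frac{Mg}{4\Lambda^2w}.
\]
From each such group take one remaining component. Among the $g$ columns of its relay, one contains at least $a^2/g=g^3/(16\Lambda^2d^2)$ of its walks. Select these walks. By (R1), they route distinct pairs with congestion $\kappa$. Walks from different groups do not meet, so the same is true of all selected walks together.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first show how to separate half of the pairs.

\begin{lemma}\label{lem:half}
Let $\alpha=2^{13}\Lambda^4\Gamma^4\gamma^{-3}\log^3n\le\lambda^{O(1)}$. Given $0<b\le k$, we can find either a vertex set of capacity at most $b$ that separates at least $k/2$ pairs, or a routing of at least $b/\alpha$ pairs with congestion $\kappa$.
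\end{lemma}
\begin{proof}
Let $\theta=b/(32\Gamma^4k\log^2n)\le1$. We maintain a subgraph $G'$ and a set $W$ of \emph{active} pairs, initially $G$ and $[k]$. While some active pair is connected in $G'$, we perform the following step.
\begin{enumerate}
\item Let $p$ be the largest number of active pairs that form an incidence of $G'$ with a single vertex. Let $w$ be the power of two with $w\le p<2w$, and let $d=\lceil\theta w\rceil\le n$.
\item Apply Lemma~\ref{lem:block} to $W$ and $w$. Then apply Lemma~\ref{lem:relay} to the resulting block and $d$.
\item If the outcome is a relay, store it and remove its pairs from $W$. If the outcome is an efficient set, delete it from $G'$.
\end{enumerate}
Each step removes a pair or a vertex, so there are at most $2n$ steps. The value $w$ never increases. We call the steps with the same $w$ a \emph{phase}. There are at most $\log k+1\le2\log n$ phases.

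\medskip\noindent\textbf{The deleted vertices have capacity at most $b$.}
Fix a phase, and let $\E$ be the set from Lemma~\ref{lem:block}. It only shrinks during the phase, and $1\le|\E|\le n^2$ before each step. A set $X$ is deleted only if $d>1$, and then $d\le2\theta w$. By Lemmas~\ref{lem:block} and~\ref{lem:relay}, the fraction of $\E$ that $X$ destroys is at least
\[
\frac{c(X)}{2\theta w}\cdot\frac{w}{4\Gamma^4k}=\frac{c(X)}{8\theta\Gamma^4k}=:\varphi(X).
\]
So $\varphi(X)\le1$, and the deletion multiplies $|\E|$ by at most $e^{-\varphi(X)}$. The values $\varphi(X)$ of all deletions of the phase except the last therefore sum to at most $\ln n^2$. With the last one, they sum to at most $2\ln n+1\le2\log n$. Hence a phase deletes capacity at most $16\theta\Gamma^4k\log n$, and all phases together delete at most $b$.

\medskip\noindent\textbf{The two outcomes.}
At the end, the deleted vertices separate all active pairs. If at least $k/2$ pairs are active, we return the deleted vertices. Otherwise, the relays of some phase contain at least $k/(4\log n)$ pairs. They are all $(g,d)$-relays for the same $d\ge\theta w$ and the same $g\ge\gamma d$. They lie in the graph as it was at the start of the phase. All of their pairs were active at that time, so in that graph no vertex lies between the terminals of more than $2w$ of them. Lemma~\ref{lem:combine} routes at least
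\[
\frac{k}{256\Lambda^4\log n}\cdot\gamma^3\theta=\frac b\alpha
\]
pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Discard the pairs with no $s_i\leadsto t_i$ path. If none is left, return the empty routing and the empty cover. Otherwise let $k'$ be the number of pairs that are left.

Apply Lemma~\ref{lem:half} to these pairs with $b=\frac12,1,2,4,\ldots$ until it returns a vertex set. If $b$ exceeds $k'$ first, take the set of their sources instead. For $b=\frac12$ the outcome is a routing, because the empty set separates no pair. So for the final value of $b$ we have a set of capacity at most $b$ that separates at least half of the pairs. From the preceding value we have a routing of at least $b/(2\alpha)$ pairs.

Discard the separated pairs and repeat. After at most $\log k+1$ repetitions no pair is left. Let $X$ be the union of the vertex sets found, and let $I$ be the set of pairs in the largest routing found. This routing has congestion $\kappa$, the set $X$ separates all pairs, and
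\[
c(X)\le2\alpha(\log k+1)\,|I|\le\lambda^{O(1)}|I|.
\]
Undoing the normalization gives the required routing and cover.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:multicut}]
Let $F$ be the value of a maximum fractional multiflow, which we may assume to be finite. By LP duality, $F$ is also the least cost of a fractional multicut. If $F=0$, then the elements of capacity zero form a multicut. Otherwise scale the capacities so that $F=n$, and replace each finite capacity $c(x)$ by $\lfloor c(x)\rfloor+1$. Some optimal fractional multicut has all values at most $1$, so its cost is now at most $2n$. Hence every family of paths between terminal pairs with congestion $3$ has at most $6n$ members.

Apply Theorem~\ref{thm:main} with $n^C$ copies of each pair, where $C$ is a constant. It returns a cover $(X,D)$ of cost at most $6n\,(h\log n^{C+1})^{O(1)}$, where the exponent does not depend on $C$. Since $h\le n+1$, this is less than $n^C$ when $C$ is large enough. So $D$ misses a copy of every pair, and $X$ is a multicut of capacity at most $(h\log n)^{O(1)}F$.
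\end{proof}

\section{Conclusion \& Open Questions}\label{sec:open}

Excluding a minor is enough to make directed routing with arbitrary demands approximable within a polylogarithmic factor under constant congestion. Congestion $3$ suffices in general, and congestion $2$ suffices on DAGs. The following questions remain.
\begin{itemize}
\item Does Theorem~\ref{thm:main} hold with congestion $2$ when there are directed cycles? It would be enough to improve the congestion in Lemma~\ref{lem:relay}, since the rest of the proof adds none.
\item Can $\log n$ be replaced by $\log k$? This would give a guarantee in terms of the parameter alone, in the spirit of the question on parameterized approximation in~\cite{Chitnis}.
\item What is the best ratio on planar digraphs? We have not optimized the exponent, and our proof gives one in the hundreds. For edge capacities in undirected planar graphs the ratio is constant~\cite{SS}.
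\end{itemize}

\end{document}
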